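\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\N{\mathbb N}
\def\K{\mathbb K}\def\F{\mathbb F}
\def\SL{\operatorname{SL}}\def\Ad{\operatorname{Ad}}\def\pr{\operatorname{pr}}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\fl{\mathfrak l}\def\fj{\mathfrak j}
\def\fr{\mathfrak r}\def\fs{\mathfrak s}\def\fn{\mathfrak n}\def\fa{\mathfrak a}
\def\fv{\mathfrak v}\def\fw{\mathfrak w}\def\fsl{\mathfrak{sl}}
\def\cM{\mathcal M}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\HH{\mathsf H}\def\II{\mathsf I}\def\DD{\mathsf D}\def\Hb{\overline{\mathsf H}}
\def\vq{\mathbf q}\def\vp{\mathbf p}\def\vt{\mathbf t}\def\ve{\varepsilon}

\begin{document}
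\title{Gallagher's theorem for systems of linear forms\\ on weakly non-planar manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Beresnevich, Kleinbock and Margulis showed that weakly non-planar analytic manifolds of $m\times n$ matrices are strongly extremal, and raised the problem of a multiplicative Khintchine--Groshev theory for them. We solve this problem for all $m$ and $n$: Gallagher's zero-one law holds on every such manifold, both for convergence and for divergence. The main step is a sharp measure estimate for systems of linear inequalities which is uniform in all the weights. It rests on two further results. One is an equidistribution theorem with a power saving for unipotent flows of square zero in arbitrary dimension. The other says that weak non-planarity forces every group which can capture such a flow to be transitive on vectors.
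\end{abstract}

{\small\noindent\emph{Key words and phrases}: multiplicative Diophantine approximation, linear forms, weak non-planarity, Khintchine-type theorems, unipotent flows}

\section{Introduction}

Let $M_{m,n}$ be the space of real $m\times n$ matrices and let $d=m+n$. For a real vector $\mathbf x$ put $\Pi(\mathbf x)=\prod|x_i|$ and $\Pi_+(\mathbf x)=\prod\max\{1,|x_i|\}$. Given a non-increasing $\psi:\N\to(0,\infty)$, a matrix $Y\in M_{m,n}$ is called \emph{multiplicatively $\psi$-approximable} if for infinitely many $\vq\in\Z^n$ there is $\vp\in\Z^m$ with
\begin{equation}\label{mult}
\Pi(Y\vq-\vp)<\psi\big(\Pi_+(\vq)\big).
\end{equation}
Lebesgue almost no $Y$, or almost every $Y$, has this property according as
\begin{equation}\label{sum}
\sum_{k=2}^\infty\psi(k)(\log k)^{m+n-2}
\end{equation}
converges or diverges. For $n=1$ this is Gallagher's theorem \cite{Ga}; for matrices see \cite{KM99}.

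The problem becomes much deeper when $Y$ is confined to a submanifold $\cM$. One calls $\cM$ \emph{strongly extremal} if the convergence statement holds on $\cM$ for the functions $\psi(k)=k^{-1-\ve}$. Kleinbock and Margulis \cite{KM98} proved this for non-degenerate manifolds of vectors. For matrices, Beresnevich, Kleinbock and Margulis \cite{BKM} introduced the following condition. A connected analytic manifold $\cM\subset M_{m,n}$ is \emph{weakly non-planar} if it lies in none of the sets
$$
\{Y:\det(AY+B)=0\},\qquad A\in M_{n,m},\quad B\in M_{n,n},\quad \operatorname{rank}(A|B)=n.
$$
When $\min\{m,n\}=1$ this says that $\cM$ lies in no affine hyperplane. They proved that such manifolds are strongly extremal. The theory of exponents has since been developed much further, see \cite{ABRS,BS}. In \cite[\S7.4]{BKM} the authors conjectured a Khintchine--Groshev theorem for these manifolds, and singled out its multiplicative version as considerably harder.

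\medskip
\noindent\textbf{Problem 1:} \emph{Does the series \eqref{sum} decide the solubility of \eqref{mult} almost everywhere on every weakly non-planar analytic manifold?}
\medskip

For vectors the convergence case is known. It is due to Bernik, Kleinbock and Margulis \cite{BeKM} when $m=1$. When $n=1$ it was proved recently by Beresnevich, Datta and Yang \cite{BDY} and by Chow, Srivastava, Technau and Yu \cite{CSTY}. The divergence case for $n=1$ has just been obtained for planar curves by Datta and Jana \cite{DJ}, after work of Chow and Yang \cite{CY} on lines and of Chow and Yu on curved hypersurfaces of large dimension (see \cite{DJ}). For $\min\{m,n\}>1$ we know of no published result on Problem~1 that goes beyond exponents.

There is a structural reason for this. On a short interval a curve $F(x)$ of matrices acts on lattices as the unipotent flow generated by its derivative. If the derivative has rank one, as it does for vectors, the points to be counted fill a convex body. If it has rank two, they lie near a quadric cone of signature $(2,2)$, and one faces a quantitative Oppenheim problem. In general one needs Ratner's theorem \cite{Ra} with a polynomial rate. Such theorems are available in rank two \cite{LMW,LY,LMWY}, for products of $\SL_2$ \cite{LMY}, and under an irreducibility hypothesis \cite{Lin}. They do not cover the flows met here, which have large centralisers and many intermediate subgroups, not all of them reductive.

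In the present paper we answer Problem~1 affirmatively. The results are stated in \S\ref{main}, and in \S\ref{deduce} the main theorem is reduced to two estimates on curves. After some preliminaries in \S\ref{prelim}, we show in \S\ref{groups} that weak non-planarity permits only transitive intermediate groups. The equidistribution theorem is proved in \S\ref{equi} and the two estimates in \S\ref{end}. The last section lists some remaining questions.

\section{Main results}\label{main}

\begin{theorem}[Main Theorem]\label{t1}
Let $\cM$ be a connected weakly non-planar analytic submanifold of $M_{m,n}$ and let $\psi$ be non-increasing. If \eqref{sum} converges, then almost no point of $\cM$ is multiplicatively $\psi$-approximable. If \eqref{sum} diverges, then almost every point of $\cM$ is.
\end{theorem}

In particular the $\ve$ in strong extremality can be replaced by the exact power of the logarithm.

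\begin{corollary}
For almost every $Y\in\cM$,
$$
\liminf_{\|\vq\|\to\infty}\ \Pi_+(\vq)\big(\log\Pi_+(\vq)\big)^{\kappa}\min_{\vp}\Pi(Y\vq-\vp)=
\begin{cases}0&\text{if }\kappa\le m+n-1,\\ \infty&\text{if }\kappa>m+n-1.\end{cases}
$$
\end{corollary}

In the next two statements $I$ is a compact interval and $F:I\to M_{m,n}$ is a weakly non-planar analytic curve such that no entry of $F'$ vanishes on $I$. We write $F_i$ for the $i$-th row of $F$, $\langle\cdot\rangle$ for the distance to $\Z$, and $|\cdot|$ for Lebesgue measure.

\begin{theorem}\label{t2}
There is $c>0$ such that for all $\eta_1,\dots,\eta_m\in(0,1]$ and $Q_1,\dots,Q_n\ge1$ the set of $x\in I$ for which the system
$$
\langle F_i(x)\vq\rangle\le\eta_i\quad(1\le i\le m),\qquad |q_j|\le Q_j\quad(1\le j\le n)
$$
has a solution $\vq\in\Z^n\smallsetminus\{0\}$ is of measure
$\ \ll\ \eta_1\cdots\eta_m\,Q_1\cdots Q_n+(Q_1\cdots Q_n)^{-c}$.
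\end{theorem}

For $\vt\in[0,\infty)^d$ with $t_1+\dots+t_m=t_{m+1}+\dots+t_d=:|\vt|$ put
$$
g_\vt=\operatorname{diag}(e^{t_1},\dots,e^{t_m},e^{-t_{m+1}},\dots,e^{-t_d}),\qquad
u_Y=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix}.
$$
Let $X$ be the space of unimodular lattices in $\R^d$ with its invariant probability measure. Lipschitz constants refer to a right-invariant metric on the acting group, and $\|f\|_{\rm Lip}$ includes the supremum norm.

\begin{theorem}\label{t3}
Let $\vt/|\vt|$ range over a compact set of vectors with distinct positive coordinates. There is $c>0$ such that for all intervals $I'\subset I$ and all $f:X\to\R$
$$
\int_{I'}f(g_\vt u_{F(x)}\Z^d)\,dx=|I'|\int_Xf+O\big(e^{-c|\vt|}\|f\|_{\rm Lip}\big).
$$
\end{theorem}

We shall use three facts from \cite[\S\S4--5]{BKM}. Weak non-planarity passes to the transpose. It passes to submatrices. It means that for each $m$-dimensional $W\subset\R^d$ there is $x$ such that $u_{F(x)}W$ projects isomorphically onto the first $m$ coordinates.

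\section{Proof of Theorem \ref{t1}}\label{deduce}

Here we assume Theorems \ref{t2} and \ref{t3}.

\subsection{Reduction to curves}
Parametrise $\cM$ locally by an analytic map $F$ on a ball. The functions $\det(AF+B)$ lie in the span of $1$ and the minors of $F$. Choose finitely many points at which evaluation is injective on this span. This is an open condition, so we may take the points on a polynomial arc $\gamma$ in the ball, and we may let $\gamma$ pass through any prescribed point. Injectivity is expressed by an analytic determinant, so it persists for almost every small translate $z+\gamma$. The curves $F(z+\gamma(x))$ are then weakly non-planar, and by Fubini's theorem it suffices to treat curves. The entries of such a curve are non-constant. We may therefore restrict to an interval $I$ as in \S\ref{main}.

\subsection{Convergence}
We may assume $\psi(k)\ge k^{-2}$. Given a solution of \eqref{mult}, take integers $b_j\ge0$ with $2^{b_j-1}<\max\{1,|q_j|\}\le2^{b_j}$, and let $k=\sum b_j$. For large $k$ there are integers $a_i\ge0$ with
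$$
\langle F_i(x)\vq\rangle\le2^{-a_i},\qquad \textstyle\sum a_i=\lfloor-\log_2\psi(2^{k-n})\rfloor-m\ll k .
$$
For each $k$ there are $O(k^{d-2})$ choices of $(a,b)$. By Theorem~\ref{t2} each accounts for measure $\ll2^k\psi(2^{k-n})+2^{-ck}$. The total is finite when \eqref{sum} converges, and the Borel--Cantelli lemma applies.

\subsection{Divergence}
For $d=2$ this is Khintchine's theorem, so let $d\ge3$. As in \cite{CY,DJ} we work in a narrow cone. Put $V_k=\min\{1,2^k\psi(2^k)\}$. Then $\sum k^{d-2}V_k=\infty$, even after the $k$ with $V_k<k^{-d}$ are discarded. For $\beta=(a,b)\in\N^m\times\N^n$ with $\sum a_i=\sum b_j=k$ let $B_\beta\subset\R^d$ be the box
$$
0<y_1<V_k2^{-a_1},\qquad 2^{-a_i-1}<y_i<2^{-a_i}\ \ (i\ge2),\qquad 2^{b_j-1}<q_j<2^{b_j}.
$$
These boxes are disjoint and have volume $\asymp V_k$. A point of $u_Y\Z^d$ in $B_\beta$ gives a solution of \eqref{mult}.

Let $\chi_\beta:\R^d\to[0,1]$ be a standard bump function supported in $B_\beta$ and equal to $1$ on its middle half. Let $f_\beta(\Lambda)$ be the maximum of $\chi_\beta$ over the primitive vectors of $\Lambda$. The first and second moment formulas of Siegel and Rogers \cite{Ro} give
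\begin{equation}\label{rogers}
\mu_\beta:=\int_Xf_\beta\asymp V_k,\qquad \int_Xf_\beta f_{\beta'}\ll\mu_\beta\mu_{\beta'}\quad(\beta\ne\beta').
\end{equation}
With $\vt=\beta\log2$, the function $f_\beta\circ g_\vt^{-1}$ has Lipschitz norm $k^{O(1)}$.

Fix a compact neighbourhood as in Theorem~\ref{t3}, with its constant $c$, and then a small $\eta>0$. Keep only those $\beta$ for which $\beta/k$ is within $\eta$ of a fixed interior point of this neighbourhood. There are $\asymp_\eta k^{d-2}$ of them for large $k$. Group the values of $k$ into blocks $[(1+\eta)^i,(1+\eta)^{i+1})$, and keep one residue class of $i$ to a large modulus, chosen so that still $\sum\mu_\beta=\infty$.

Write $\phi_\beta(x)=f_\beta(u_{F(x)}\Z^d)$. By Theorem~\ref{t3}, $\int_{I'}\phi_\beta=|I'|\mu_\beta+O(e^{-ck/4})$. We claim that for $\beta\neq\beta'$ with $k\le k'$
$$
\int_{I'}\phi_\beta\phi_{\beta'}\ll|I'|\mu_\beta\mu_{\beta'}+e^{-ck/4}\mu_{\beta'}+e^{-ck'/4}.
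$$
If $k,k'$ are in the same block, then $(f_\beta f_{\beta'})\circ g_{\vt'}^{-1}$ has Lipschitz norm $\ll e^{O(\eta k')}$, and we use Theorem~\ref{t3} and \eqref{rogers}. Otherwise $k/k'$ is as small as we please. Since $\phi_\beta$ has Lipschitz constant $e^{O(k)}$, the claim then follows from Theorem~\ref{t3} for $\phi_{\beta'}$ by partial integration.

By the Paley--Zygmund inequality, $\sum\phi_\beta=\infty$ on a subset of $I'$ of measure $\gg|I'|$, with a constant independent of $I'$. The Lebesgue density theorem completes the proof. \qed

\section{Preliminaries}\label{prelim}

\subsection{Tame and negligible numbers}
Theorems \ref{t2} and \ref{t3} will be proved by contradiction, and we pass to an ultralimit of a sequence of counterexamples. From now on $\R,\Q,\Z$ denote ultrapowers along a non-principal ultrafilter on $\N$. Measurable sets, functions and random variables are internal, so ordinary theorems apply to them. The constants $C,c,\alpha,\kappa$ and all implied constants are standard, and $o(1)$ means infinitesimal. By \emph{overspill} we mean countable saturation: countably many internal conditions can be met at once if every finite number of them can.

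Fix an infinite $T>0$. A number or matrix is \emph{tame} if its size is at most $e^{cT}$ for every $c>0$. It is \emph{negligible} if its size is at most $e^{-cT}$ for some $c>0$. The tame numbers form a convex subring, and the negligible ones form its maximal ideal. Recall that any subfield of a convex subring of a real closed field extends, inside the subring, to a real closed field which maps isomorphically onto the residue field.

Let $\Bbbk$ be the field of quotients of tame integers; it is algebraically closed in $\Q$. Let $\K\supset\Bbbk$ be an extension as just described. Every tame number is thus negligibly close to a unique element of $\K$, its \emph{lift}, and lifting is a ring homomorphism. By Tarski's theorem a non-empty semialgebraic set defined over $\K$ has a $\K$-point, and this point is tame.

\subsection{Non-divergence and avoidance}
For a rational subspace $W$ let $w_W$ be its primitive integer Pl\"ucker vector. Call a vector function on $I$ \emph{regular} if its coordinates lie in a fixed standard finite-dimensional space of analytic functions. The norms of such functions are uniformly $(C,\alpha)$-good \cite[\S3]{KM98}. In particular their suprema are controlled by their values on any set of measure $\gg1$. Their suprema in turn control their derivatives. We use the following form of quantitative non-divergence.

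\begin{proposition}[\cite{KM98}, {\cite[Theorem 2.2]{Kl}}]\label{KM}
Let $h(x)$ be injective linear maps from $\R^D$ to a Euclidean space such that, for each $w\in\bigwedge\R^D$, $\|h(x)w\|$ is comparable to the norm of a regular function. Let $0<\rho\le1$, and suppose that $\sup_I\|h(x)w_W\|\gg\rho^{\dim W}$ for all rational $W$. Then $h(x)\Z^D$ has a non-zero vector shorter than $\ve\rho$ only on a set of measure $\ll\ve^\alpha$.
\end{proposition}

Put $\cV=\bigwedge\R^d\oplus\bigwedge\fsl_d$. Let $g(x)$ and $N(x)\in\fsl_d$ be regular matrix functions with $|\det g|=1$ and $\|N\|\asymp1$. Let $\g\subset\fsl_d$ be a rational subalgebra of dimension $D\geq2$, and let $B=B(d)$ be a large constant. Say that $x$ is \emph{$R$-exceptional} if $g(x)\Z^d$ has a basis of length at most $R$, the distance from $N(x)$ to $\Ad(g(x))\g$ is at most $R^{-B}$, and some $w\in\cV(\Z)$ with $\g w\ne0$ satisfies
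$$
\|g(x)w\|\le R,\qquad\|N(x)g(x)w\|\le R^{-B}.
$$
The next lemma is a simple substitute for the avoidance principle of \cite{LMMS}.

\begin{lemma}\label{avoid}
Suppose that $R^{-1}\le\sup\|gw_\g\|\le R$, and that every rational subspace $0\neq\fv\subsetneq\g$ satisfies $\sup\|gw_\fv\|\ge R^B$ or $\sup\|N\wedge gw_\fv\|\ge R^{-1}$. Then the $R$-exceptional points have measure $\ll R^{-\alpha}$.
\end{lemma}

\begin{proof}
Let $h(x)$ be $\Ad g(x)|_\g$ followed by the orthogonal contraction of the line $\R N(x)$ by the factor $R^{1-B}$. Then $\|hw\|\asymp\|N\wedge gw\|+R^{1-B}\|gw\|$. So Proposition~\ref{KM} applies to the lattice $\g(\Z)$ with $\rho=R^{-B/D}$.

Let $x$ be exceptional and put $\fv=\{\xi\in\g:\xi w=0\}\ne\g$. In a short basis of $g(x)\Z^d$ this subspace is given by linear equations with integer coefficients $R^{O(1)}$, which $N(x)$ satisfies up to $R^{O(1)-B}$. By Cramer's rule $\fv\neq0$ and $\|h(x)w_\fv\|\le R^{C-B}$, where $C=C(d)$. Minkowski's theorem now gives a lattice vector of length $\ll R^{(C-B)/(D-1)}\le\rho/R$.
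\end{proof}

\section{Weak non-planarity and transitive groups}\label{groups}

In this section $|\vt|\asymp T$, and each $t_i$ is either $0$ or $\asymp T$. Let $V_0$ be the span of the basis vectors $\mathbf e_i$ with $i\le m$ and $t_i=0$. Let $V_1$ be the span of those with $i\le m$ or $t_i\ne0$. Put $V=V_1/V_0$. Let $P\subset\SL_d$ be the group acting trivially on $V_0$ and on $\R^d/V_1$. A bar denotes the image in $\SL(V)$. Put
$$
g(x)=g_\vt u_{F(x)}\in P,\qquad t_*=\max_{i,j}(t_i+t_{m+j}),\qquad N(x)=e^{-t_*}g'(x)g(x)^{-1}.
$$
Then $\|N(x)\|\asymp1$ and $N(x)^2=0$. The entries of $N(x)$ in rows or columns with $t_i=0$ are negligible.

\subsection{Two lemmas in linear algebra}
Call a subspace $W\subset\R^d$ \emph{special} if $W\subset V_0$ or $W\supset V_1$. Part (i) below is a version of the basic lemma of Shah and P.~Yang, see \cite{PY}.

\begin{lemma}\label{basic}
{\rm(i)} $\sup_I\|g(x)w\|\gg\|w\|$ for all $w\in\cV$.

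{\rm(ii)} If $W\subset\R^d$ is rational and $\sup_I\|g(x)w_W\|$ is tame, then $W$ is special.
\end{lemma}

\begin{proof}
Let $W$ be a real subspace which is not special, with Pl\"ucker vector $w$. We claim that $u_{F(x)}w$ has a coordinate, not identically zero, which $g_\vt$ multiplies by at least $e^{t_i}$ for some $t_i>0$.

Suppose $\dim W\le m$. For generic $x$ the first $m$ coordinates span the dual of $u_{F(x)}W$. Those with $t_i>0$ do not all vanish on it, because the rows of $F$ are non-planar and $W\not\subset V_0$. So one of them is part of a basis, and this gives the required minor. For $\dim W>m$ apply the same argument to $W^\perp$ and the transpose of $F$.

For (i) it suffices to show that no $w\ne0$ has $u_{F(x)}w$ in the contracted subspace of $g_\vt$ for all $x$. There are finitely many such subspaces, so we may take $\vt$ standard and rational. Each $x$ filters $\R^d$ by the growth rate under $g_{s\vt}u_{F(x)}$ as $s\to\infty$. A special subspace has rate $0$ at every $x$. By the claim, any other subspace has positive rate outside a bounded number of points. So the filtrations at sufficiently many distinct points form a semistable family of slope $0$. Tensor products of semistable families are semistable \cite[Theorem~4.1]{FW}. Hence every line in $\cV$ has non-negative rate at one of these points.

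In (ii), $w_W$ is tame by (i), and the coordinates in the claim are negligible for all $x$. By the \L ojasiewicz inequality on the Grassmannian, $W$ is negligibly close to a special subspace. As $w_W$ is a tame integer vector, $W$ is special.
\end{proof}

\begin{lemma}\label{trans}
Let $Q\subset\SL(V)$ be the identity component of a self-adjoint real algebraic group. Suppose that its Lie algebra, with Iwasawa decomposition $\mathfrak k+\fa+\fn$, contains a non-zero matrix of square zero. Let $\lambda\in\fa$ be dominant and invertible, and let $V^+$ and $V^-$ be the sums of its positive and negative eigenspaces. Assume that $V^+$ is the only $(\fa+\fn)$-invariant subspace of its dimension.

Then $Q$ is an almost direct product of a compact group and a simple group $S$ which is transitive on $V\smallsetminus\{0\}$. Up to duality, the restricted weights of $V$ are those of the standard representation of type $A$ or $C$.
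\end{lemma}

\begin{proof}
If $v\in V^-$ is a non-zero weight vector with $\fn v\subset V^+$, then
\begin{equation}\label{gen}
\fn v+\fn V^+=V^+.
\end{equation}
Otherwise we could add $v$ to an $\fa$-invariant hyperplane of $V^+$ containing the left side, and get a second invariant subspace.

Let $\mu$ be a minimal weight of $V^+$ and $\nu$ a maximal weight of $V^-$. By \eqref{gen}, $\mu-\nu$ is a simple root, and its root space maps each non-zero $v\in V_\nu$ onto $V_\mu$. Hence every weight of $V^+$ exceeds every weight of $V^-$ in the root order. In particular the centre of $Q$ is compact.

Let $\fs$ be the sum of the non-compact simple ideals. On a non-zero $\fs$-submodule $\lambda$ has trace zero. So the submodule meets $V^-$, and by \eqref{gen} it contains $V^+$. Thus $V$ is irreducible. Sort the weights into levels by height. The $\mu$'s form one level and the $\nu$'s the next. Since the simple roots are linearly independent, one of these two levels is a single weight.

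Suppose $\fs$ is not simple. Then the set of weights is a product, and only its top and bottom levels are single weights. By symmetry we may assume that the top weight $(\omega_1,\omega_2)$ is the only one positive on $\lambda$, and that $\omega_1(\lambda)\ge\omega_2(\lambda)$. The Weyl orbit of $\omega_2$ sums to zero, so it contains $\omega'\neq\omega_2$ with $\omega'(\lambda)\ge-\omega_2(\lambda)$. The weight $(\omega_1,\omega')$ gives a contradiction.

So $\fs$ is simple. Its matrices of square zero form a closed invariant cone, which must meet the highest root space non-trivially. Therefore every weight pairs with the coroots of the longest roots to $0$ or $\pm1$.

Suppose the set of weights is symmetric. Then $\nu=-\mu$, so half of a simple root is integral. This forces type $C_k$, $k\geq1$, with $\mu=e_k$ in the usual notation. Every weight has coordinates $0,\pm1$, an odd number $p$ of them non-zero. If $p\ge3$, the weight $e_1-e_2-\dots-e_p$ is not comparable with its negative, which is impossible. So the weights are the $\pm e_i$.

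If the set is not symmetric, it is a minuscule orbit of type $A$, $D_k$ with $k\ge5$ odd, or $E_6$. Apart from the standard orbit and its dual, the possibilities are $\bigwedge^j\R^k$ with $k\ge5$ and $2\le j\le k-2$, a half-spin orbit, and the $27$ weights of $E_6$. Their single-weight levels are the top and bottom $2$, $3$ and $4$ levels respectively. Thus $V^+$, say, has at most that many weights. But the remaining weights contain a subset with sum zero, which is absurd. Indeed, in the first case take the intervals of length $j$ in a cyclic order for which the two top $j$-sets are not intervals. In the other two cases the weights split into at least four quadruples, or into nine triples, with sum zero.

In both surviving cases $(\mu,\nu)$ is Weyl conjugate to the pair formed by the highest and the lowest weight. So for every non-zero lowest weight vector $v$, the space $\fs v$ contains the highest weight space. It is invariant under the negative root spaces, so $\fs v=V$. The closed invariant cone $\{v:\fs v\ne V\}$ therefore contains no lowest weight vector, and so it is $\{0\}$. All orbits in the connected set $V\smallsetminus\{0\}$ are thus open.
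\end{proof}

\subsection{The group attached to the curve}
We consider the following conditions on a connected $\Bbbk$-group $G\subset P$ with Lie algebra $\g$. Here $\fr$ is the kernel of $\g\to\fsl(V)$, and $G$ acts through $G(\R)^\circ$.
\begin{itemize}
\item[(G1)] $\bar G$ is simple as a real Lie group and transitive on $V\smallsetminus\{0\}$, and every proper ideal of $\g$ lies in $\fr$.
\item[(G2)] $G$ is transitive on $(v+V_1)\smallsetminus V_0$ for every $v\in\R^d$.
\end{itemize}
Say that $N\in\g(\K)$ is \emph{generic for $G$} if $N^2=0$, $N$ is the nilpositive element of an $\fsl_2$-triple in $\g(\K)$, and every tame $w\in\cV(\Z)$ with $Nw$ negligible is fixed by $G$.

Call $x$ \emph{good} if $g(x)=b\gamma$ with $b\in P$ tame and $\gamma\in P(\Z)$. In that case let $N_x$ be the lift of $b^{-1}N(x)b$. By Proposition~\ref{KM} and Lemma~\ref{basic}(i), for each tame $R$ all points outside a set of measure $1/R$ are good.

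\begin{proposition}\label{hull}
There is a group $G$ satisfying {\rm(G1)} and {\rm(G2)} such that $\gamma G\gamma^{-1}$ is a $\Bbbk$-group for all good $x$. For every tame $R_0$ there is a compact set $I_0$ of good points with $|I\smallsetminus I_0|\le1/R_0$ on which $N_x$ is generic for $\gamma G\gamma^{-1}$. If the numbers $t_i/T$ have distinct positive standard parts, then $G=\SL_d$.
\end{proposition}

\begin{proof}
Let $\cW$ be the set of $w\in\cV(\Z)$ for which $\sup_I\|g(x)w\|$ is tame. Let $G_1$ be the identity component of their common stabiliser. By Lemma~\ref{basic}(i) it is a $\Bbbk$-group, and clearly $G_1\subset P$.

For good $x$ the vectors in $\gamma\cW$ are tame, so $\gamma G_1\gamma^{-1}$ is a $\Bbbk$-group too. Hence, if a rational subspace $W$ of $\R^d$ or $\fsl_d$ is attached canonically to $G_1$, then $g(x)w_W$ is tame for all good $x$, and so $w_W\in\cW$. By Lemma~\ref{basic}(ii),
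\begin{equation}\label{canon}
\text{every canonical rational subspace of $\R^d$ is special.}
\end{equation}
For $w\in\cW$ the derivative $e^{t_*}N(x)g(x)w$ of $g(x)w$ is tame. Therefore $N_x$ kills $\gamma\cW$, and so lies in the Lie algebra of $\gamma G_1\gamma^{-1}$. It has square zero, and it has the same non-zero rank as $\bar N_x$.

\smallskip\noindent\emph{Step 1: condition {\rm(G1)}.}
Apply \eqref{canon} to the fixed space of the unipotent radical of $\bar G_1$. It shows that $\bar G_1$ is reductive. Let $S_1\ne1$ be its derived group and let $Q$ be the identity component of the real normaliser of $S_1$. After conjugation by a $\K$-matrix, which only affects tame factors below, $Q$ is self-adjoint. The coset $\bar\gamma Q$ is a component of a variety over $\Bbbk$, so it has a $\K$-point. Thus for good $x$
$$
\bar g(x)=(\text{tame})\cdot k_1e^{\lambda(x)}k_2\cdot(\text{tame}),
$$
where $k_1e^{\lambda(x)}k_2$ is a Cartan decomposition in $Q$ and the last factor does not depend on $x$. Up to $o(T)$, the eigenvalues of $\lambda(x)$ are the non-zero numbers among the $t_i$ and $-t_{m+j}$. The spaces $V^\pm$ are constant on a set of $x$ of measure $\gg1$.

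Suppose that $W\ne V^+$ is $(\fa+\fn)$-invariant and has the same dimension. Then $W$ meets $V^-$ non-trivially. So does $qW$ for $q$ in the open Bruhat cell, and hence for all $q\in Q$. Therefore the Pl\"ucker vector of a fixed subspace is expanded by $\bar g(x)$ by at most $e^{|\vt|-cT}$, on a set of measure $\gg1$. The top minor of its image under $\bar u_{F(x)}$ is then negligible on all of $I$. By compactness this contradicts the weak non-planarity of the corresponding submatrix of $F$.

So Lemma~\ref{trans} applies. Since $S_1$ is non-compact and normal in $Q$, it contains $S$. The $\Q$-simple factor of $S_1$ containing $S$ has unbounded orbits on lattices, by transitivity. It is therefore isotropic, has no compact factors, and equals $S$. Let $G$ be the smallest normal subgroup of $G_1$ mapping onto $S$. It is canonical, and it is generated by its Levi subgroups. This gives (G1). Under the last hypothesis of the proposition, $V=\R^d$ and the weights are simple and not symmetric, so $S=\SL_d$.

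\smallskip\noindent\emph{Step 2: condition {\rm(G2)}.}
By \eqref{canon}, $G$ fixes no non-zero functional on $V_1$ and no non-zero vector of $\R^d/V_0$. Regard $S$ as a Levi subgroup, and split $\R^d=V_0\oplus V\oplus V_2$ under $S$. It suffices to show that $\g v=V_1$ for $v\notin V_0$. Let $\xi\in V_1^*$ vanish on $\g v$.

If $v\in V_1$, then $\fs v=V$. So $\xi$ vanishes on $V$ and is $S$-invariant. By transitivity it vanishes on $\fr V$. Hence it is $G$-invariant, and so it is zero.

If $v\notin V_1$, let $v_2\neq0$ be its component in $V_2$. The image of $\fr v_2$ in $V$ is a non-zero $S$-module, so it is $V$. Moving $v$ in its orbit, we may assume $v\in V_0+V_2$. Then $\fr v$ is an $S$-module containing $V$, and again $\xi$ is $S$-invariant. The form $\xi(X_1X_2v)$ on $\fr\times\fr$ is symmetric, and it depends only on the images of $X_1v$ and $X_2v$ in $V$. A group transitive on $V\smallsetminus\{0\}$ preserves no non-zero quadratic form. So $\xi(\fr V)=0$, and $\xi=0$ as before.

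\smallskip\noindent\emph{Step 3: the triple.}
We work over $\K$ and omit $\gamma$. By the Jacobson--Morozov theorem there is a triple $(N_1,h_1,N_1^-)$ in $\fs$ with $\bar N_1=\bar N_x$. The difference $N_x-N_1$ lies in the Lie algebra $\fr_1$ of the unipotent radical of $G_1$, and $\fr_1=[N_1,\fr_1]\oplus\ker(\operatorname{ad}N_1^-|_{\fr_1})$. Conjugating by this radical, one step of its central series at a time, we bring $N_x$ into the Slodowy slice $N_1+\ker\operatorname{ad}N_1^-$. But $N_x$ and $N_1$ have square zero and equal rank, and the slice meets the conjugacy class of $N_1$ only in $N_1$. So $N_x$ is $G_1$-conjugate to $N_1$, and it belongs to a triple in $\g$.

\smallskip\noindent\emph{Step 4: genericity.}
We have $w_\g\in\cW$. If $\fv\subsetneq\g$ and $w_\fv\in\cW$, then $\fv$ is an ideal, so $\fv\subset\fr$. At a fixed good point this gives $\|N\wedge gw_\fv\|\ge1/R_1$, with $R_1$ tame and independent of $\fv$. So Lemma~\ref{avoid} applies for all large tame $R$, and by overspill for all $R$ from there up to $e^{cT}$. Remove the $R$-exceptional points for all powers of two in this range, starting from a sufficiently large tame value. At each remaining good point $N_x$ is generic.
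\end{proof}

\subsection{A mean value bound}
By the theorem of Borel and Harish-Chandra, $Z_x=g(x)G(\R)^\circ\Z^d$ carries a probability measure invariant under $g(x)G(\R)^\circ g(x)^{-1}$. Let $\operatorname{vol}'$ be the sum of the Lebesgue measures on the cosets of $V_1$ which meet $\Z^d$.

\begin{lemma}\label{siegel}
For all $x$ and all Borel sets $E\subset\R^d\smallsetminus V_0$ we have
$\int_{Z_x}\#(\Lambda\cap E)\,d\Lambda\ll\operatorname{vol}'(E)$.
\end{lemma}

\begin{proof}
By (G2), on each coset the left side is a constant multiple of Lebesgue measure. To bound the constants we may conjugate by an element of $P$. We arrange that $S$ is one of finitely many standard self-adjoint groups. Take for $E$ the product of a unit cube in $V_0$ and a unit ball in $V$. Then $\#(\Lambda\cap E)\ll\alpha(\bar\Lambda)$. Here $\bar\Lambda$ is the induced lattice in $V$, and $\alpha(\bar\Lambda)$ is the largest reciprocal covolume of its subgroups.

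The maximal compact subgroup $K$ of $S$ is transitive on the unit sphere. Let $w$ be a unit Pl\"ucker vector of a subspace $W$ of dimension $0<j<\dim V$, and let $B_1$ be the unit ball. For $a\in S$,
$$
\int_K\|akw\|^{-1}dk\asymp\int_K\operatorname{vol}_j(kW\cap a^{-1}B_1)\,dk\asymp\int_{a^{-1}B_1}\|v\|^{j-\dim V}dv ,
$$
and this tends to $0$ as $a\to\infty$. The system of inequalities of Eskin, Margulis and Mozes \cite[\S5]{EMM} now gives a fixed $a$ and a function $\beta\asymp\alpha$ with $\int_K\beta(ak\bar\Lambda)\,dk\le\frac12\beta(\bar\Lambda)+C$. Iterating, and integrating truncations of $\beta$, we get $\int\beta\le2C$ for every $S$-invariant probability measure.
\end{proof}

\section{Equidistribution of unipotent orbits}\label{equi}

\begin{theorem}\label{t4}
Let $G\subset P$ be a connected $\Bbbk$-group satisfying {\rm(G1)} and let $N$ be generic for $G$. Put $Z=G(\R)^\circ\Z^d$, and let $f:Z\to[0,1]$ have a tame Lipschitz constant. Then for every $c>0$
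$$
e^{-cT}\int_0^{e^{cT}}f\big(\exp(sN)\Z^d\big)\,ds-\int_Zf\qquad\text{is negligible.}
$$
\end{theorem}

As in \cite{LMW,LY,BH}, we show that the orbit has almost full dimension and then use a spectral gap in the manner of Venkatesh \cite{Ve}. Lemma~\ref{step} is an entropy form of the subcritical estimate of B\'enard and He \cite{BH}, and the notion of saturation is adapted from Hochman \cite{Ho}. We use no supercritical projection theorem. In its place is a drift argument modelled on \cite{Ra,EMV,BQ}, with invariance replaced by a bounded loss of entropy.

\subsection{Set-up}
Conjugate by a $\K$-matrix so that the triple generates a group $H\cong\SL_2(\R)$ acting on the standard basis by copies of the standard and trivial representations. From now on $G$ is the conjugated real group, $D=\dim G$, $y_0$ is the base point and $u_s=\exp(sN)$. Let $u_s^-=\exp(sN^-)$ be the transpose, $A\subset H$ the positive diagonal subgroup, and $\mathcal C$ the centraliser of $H$ in $G$.

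The weight spaces of $A$ are $\g_{-2},\dots,\g_2$. We put $\g^+=\g_1\oplus\g_2$; note that $\g_2$ is central in $\g^+$. Since $H$ is self-adjoint, orthogonal complements of $H$-modules are $H$-modules. Also $N\perp\fr$, because the trace form vanishes on $\g\times\fr$.

\begin{lemma}\label{gap}
For $\phi\in L^2(Z)$ of mean zero, $|\langle u_s\phi,\phi\rangle|\ll|s|^{-\kappa}\|\phi\|_1^2$, where $\|\cdot\|_1$ is the first $L^2$ Sobolev norm along $H$.
\end{lemma}

\begin{proof}
It suffices to show that $H$ has a dense set of matrix coefficients in $L^p$ for a standard $p$. Functions invariant under $\exp\fr$ live on a congruence quotient of the simply connected cover of $S$. For them this is property $(\tau)$ \cite{Cl}, in the form uniform over $\Q$-structures given in \cite[\S6.7]{EMV} and \cite[\S4]{EMMV}.

As an $H$-module, $\fr$ is a sum of standard and trivial representations. Each standard summand generates a plane or a Heisenberg group. On the orthogonal complement of the vectors fixed by such a group, $H$ has coefficients in $L^{4+\ve}$. Indeed, where the centre acts trivially the action of $H$ is tempered \cite[V.3.3]{HT}, and elsewhere it has the Weil representation as a tensor factor.

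By the Mautner phenomenon \cite{Mo}, a vector fixed by all these groups is fixed by the ideal generated by $[\h,\fr]$. This ideal is $\fr$. Indeed, by (G1) the algebra $\g$ is perfect, and $\fr$ is central modulo this ideal.
\end{proof}

We need a bound for volumes. By Chevalley's theorem, $G$ is the identity component of the stabiliser of a tame lattice vector in some representation. A point of $Z$ with a basis of length at most $R$ assigns to this vector integer coordinates of size $(RR_1)^{O(1)}$, with $R_1$ tame. Close points with equal coordinates lie on the same local $G$-orbit. Hence this part of $Z$ has Riemannian volume $(RR_1)^{O(1)}$.

If $a\in A$ is tame and $w$ is a lattice vector of $y_0$ in $\cV$, then
\begin{equation}\label{fixed}
\sup_{0\le s\le e^{cT}}\|au_sw\|\ \text{ is tame}\quad\Longrightarrow\quad w\text{ is fixed by }G,
\end{equation}
since $Nw$ must be negligible. So Proposition~\ref{KM} applies to the path $au_sy_0$, with $1/\rho$ tame and independent of $a$. Considering $f\chi$ and $\chi$ for a cut-off function $\chi$, we may therefore assume that $f$ is supported on lattices with a tame basis.

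Suppose the theorem fails. Then $f_0=\pm(f-\int f)$ has mean $\sigma>0$ along the orbit, with $1/\sigma$ tame. Choose an infinite integer $\nu$ with $\nu^2=o(T)$ and put $\delta=2^{-\nu^2}$. By overspill we can take $\nu$ so large that all the tame quantities met so far are at most $\delta^{-o(1)}$. We include among them the elements of a countable subfield of $\K$ over which $\g$ is defined. Extend that subfield, as in \S\ref{prelim}, to a field $\F$ of representatives for the convex ring of numbers of size $\delta^{-O(1)}$. Non-zero elements of $\F$ have size $\delta^{O(1)}$, with exponent of either sign.

Let $a_k\in A$ act on $\g_i$ by $\delta^{-ik}$. Fix an infinite integer $\omega\le\sqrt\nu$ with $\delta^{-\omega}$ tame. There is a set of $s\in[0,e^{cT}]$, of proportion at least $\sigma/8$, for which $z=u_sy_0$ has the following properties.
\begin{itemize}
\item[($\Omega$1)] For $k\in\nu^{-1}\Z\cap[0,\omega]$ the lattice $a_{-k}z$ has a basis of length $\delta^{-o(1)}$.
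\item[($\Omega$2)] For integers $0\le k\le\omega$ and $1\le b\le\omega$, each lattice vector $w\in\cV$ of $a_{-k}z$ with $\|w\|\le\delta^{-b}$ and $\|Nw\|\le\delta^{Bb}$ is fixed by $G$.
\item[($\Omega$3)] For integers $0\le j\le\omega$, the mean of $f_0$ over some orbit segment of length $\delta^{-2j}$ containing $z$ is at least $\sigma/2$.
\end{itemize}
For ($\Omega$3), use nested partitions into such segments and discard the maximal segments of mean less than $\sigma/2$. A proportion at least $\sigma/4$ survives. Property ($\Omega$1) comes from Proposition~\ref{KM}. Property ($\Omega$2) comes from Lemma~\ref{avoid}, whose hypotheses follow from \eqref{fixed}, (G1) and $N\perp\fr$. Let $\Omega$ be the set of these points $z$.

\subsection{Entropy}
All random points below lie within bounded distance of lattices as in ($\Omega$1). This region has volume $\delta^{-o(1)}$ and injectivity radius $\delta^{o(1)}$. Let $[x]_a$ be the cell of $x$ in a partition into sets of diameter $O(\delta^a)$ such that each $\delta^a$-ball meets $O(1)$ cells. We use the same notation in Euclidean spaces and in $G$.

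Shannon entropy $\HH$ and mutual information $\II$ are divided by $\log(1/\delta)$. Thus $\HH([x]_a)\le Da+o(1)$. For $s\in[0,1]$ let $\DD(s|y)$ be the mean relative entropy of the law of $s$ given $y$ with respect to Lebesgue measure, normalised in the same way. If $s$ is uniform, it equals $\II(s;y)$. A \emph{fresh} variable is uniform on $[0,1]$ and independent of all earlier ones.

Call a random point $x\in Z$ \emph{admissible} if
\begin{itemize}
\item $\II(s;u_{-s}x)=o(1)$ for a fresh $s$, and
\item for some infinite integer $k_0\le\omega$, always $x\in p\,a_{-k_0}\Omega$ with $p\in A\mathcal C$ and $\|p\|\ll1$.
\end{itemize}
By comparing the differential entropies of $s$ and $s-\ve s'$ given $y$, one sees that
\begin{equation}\label{smooth}
x=u_sy,\quad\DD(s|y)=o(1)\quad\Longrightarrow\quad\II(s';u_{-\ve s'}x)=o(1)\quad(s'\text{ fresh},\ 0<\ve\ll1).
\end{equation}
Hence $a_{-\omega}z$ is admissible for $z$ uniform in $\Omega$. If $x$ is admissible, then so is $a_kx$ for integers $0\le k\le k_0/2$. So is $px$ for an independent bounded $p\in A\mathcal C$.

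Put $\Hb_b(x)=b^{-1}\int_b^{2b}\HH([x]_a)\,da$, and define conditional versions in the same way.

\begin{lemma}\label{step}
Let $y\in Z$ and $s\in[0,1]$ be random, and let $b\ge\max\{1,8\ell\}$. Then
$$
\Hb_b(a_\ell u_sy\,|\,s)\ge\Hb_b(y)-O\big(\ell^2/b+\DD(s|y)+\nu^{-2}\big).
$$
\end{lemma}

\begin{proof}
We omit errors $O(\DD(s|y)+\nu^{-2})$, and write $h(a)=\HH([y]_a)$. In the cells below, the group law is additive in exponential coordinates to the precision needed. Let $E_i(s)=\Ad(u_{-s})\bigoplus_{j<i}\g_j$. Let $p_i(a)$ be the entropy, given $[y]_a$ and $s$, of the position of $y$ modulo $E_i(s)$ at precision $\delta^{a+\ell}$.

Given $s$, the cell $\zeta=[a_\ell u_sy]_a$ determines $[y]_{a-2\ell}$. Inside $[y]_{a+(i-1)\ell}$, the position modulo $E_i(s)$ at precision $\delta^{a+i\ell}$ is determined by $\zeta$, and also by $[y]_{a+i\ell}$. Hence
$$
\HH\big(\zeta\,\big|\,[y]_{a+(i-1)\ell},s\big)\ge p_i\big(a+(i-1)\ell\big)+\HH\big(\zeta\,\big|\,[y]_{a+i\ell},s\big).
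$$
Summing over $i$ gives
\begin{equation}\label{chain}
\HH(\zeta|s)\ge h(a-2\ell)+\sum_{i=-1}^2p_i\big(a+(i-1)\ell\big).
\end{equation}

Let $s'$ be a conditionally independent copy of $s$ given $y$. The spaces $E_i(s)$ and $E_{1-i}(s')$ are complementary, at an angle $\gg|s-s'|^{O(1)}$. By the entropy inequality, the normalised expectation of $-\log|s-s'|$ is within the omitted error. So is $\II(s,s';y)$. Therefore
$$
p_i(a)+p_{1-i}(a)\ge h(a+\ell)-h(a).
$$
Now average \eqref{chain} over $[b,2b]$. The functions $p_i$ and $h(\cdot+\ell)-h(\cdot)$ are $O(\ell)$. Shifting their arguments by $O(\ell)$ thus changes their averages by $O(\ell^2/b)$. So the four terms $p_i$ make up the two increments from $h(a-2\ell)$ to $h(a)$.
\end{proof}

\begin{lemma}\label{defect}
If $x$ is admissible, then $Da-\HH([x]_a)$ is unbounded over standard $a$.
\end{lemma}

\begin{proof}
We first show that $\Hb_b(a_kx)\ge\Hb_b(x)-o(1)$ for integers $0\le k\le k_0$ and $b\ge1$. Write $x=u_sy$ with $s$ fresh, and put $\ell=1/\nu$. Let $s_i$ be $s$ rounded down to a multiple of $\delta^{2i\ell}$, and let $y_i=a_{i\ell}u_{s_i}y$. Then $y_{i+1}=u_{-r}a_\ell u_{s'}y_i$, where $r$ is fresh and $s'=\delta^{-2i\ell}(s_{i+1}-s_i)+\delta^{2\ell}r$. By the chain rule, the numbers $\DD(s'|y_i)$ add up to at most $\II(s;y)=o(1)$. So Lemma~\ref{step} loses only $O(\omega/\nu)+o(1)$ over all $k\nu$ steps. Finally $\Hb_b(y)\geq\Hb_b(x)-o(1)$, and $a_kx=u_{r'}y_{k\nu}$ with $\DD(r'|y_{k\nu})=o(1)$. This gives the inequality.

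Let $j\ge1$ be a standard integer. By ($\Omega$3), the point $a_{k_0-j}x$ lies in the set of $z$ for which
$$
\int_{I''}f_0(p\,a_ju_rz)\,dr\gg\sigma
$$
for some bounded $p\in A\mathcal C$ and some bounded interval $I''$. It is enough to consider $\delta^{-o(1)}$ pairs $(p,I'')$, and the inequality persists when $z$ moves by $\delta^{3j}$. Lemma~\ref{gap} and Chebyshev's inequality show that the $\delta^{3j}$-neighbourhood of this set has volume at most $\delta^{\kappa' j-o(1)}$, with $\kappa'>0$ independent of $j$. So $\HH([a_{k_0-j}x]_a)\le Da-\kappa'j+o(1)$ for $a\ge3j$. Take $b=3j$ in the first part and let $j$ grow.
\end{proof}

\subsection{Saturation}
Let $\fl\subset\g$ be a subalgebra with group $L$. Cover our region by $\delta^{-o(1)}$ flow boxes for the $L$-orbits. Let $\pi_a(x)$ record the box of $x$ and its transversal coordinate at precision $\delta^a$, using nested partitions. Say that $x$ is \emph{$\fl$-saturated} if there is $C$ such that
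$$
\HH\big([x]_a\,\big|\,\pi_a(x)\big)\ge a\dim\fl-C\qquad\text{for all standard integers }a\geq1.
$$
A bounded element of $L$ moves $x$ within $\delta^{-o(1)}$ plaques. So saturation implies that for bounded $v\in\fl$ and fresh $t$
\begin{equation}\label{line}
\II\big(t;[\exp(tv)x]_a\big)=\HH\big([\exp(tv)x]_a\big)-\HH([x]_a)+o(1)\le C'\qquad\text{for all standard }a.
\end{equation}

Call a polynomial map $\Phi:\R^2\to G$ over $\F$ with $\Phi(0)=1$ a \emph{symmetry} of $x$ if there is $C$ with the following property. For each standard $a$ one can couple $x$ with $\tau\in[0,1]^2$ and with a point $x^*$ having the law of $x$, so that
\begin{equation}\label{symm}
\operatorname{dist}\big(x^*,\Phi(\tau)x\big)\le\delta^{a-C},\qquad\HH\big([\tau]_a\,\big|\,[x]_a\big)\ge2a-C.
\end{equation}
If a bounded nilpotent $v\in\g(\F)$ satisfies \eqref{line}, then $\exp((t-t^*)v)$ is a symmetry. To see this, take for $(t^*,x^*)$ a conditionally independent copy of $(t,x)$ given $[\exp(tv)x]_a$.

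\begin{lemma}\label{generate}
A random point is saturated along the Lie algebra of the algebraic group generated by any finite set of its symmetries.
\end{lemma}

\begin{proof}
Some finite product $\Psi:\R^{2p}\to L$ of the symmetries is dominant. Each coupling defines a Markov kernel on the cells $[x]_a$ which preserves their law. Composing these kernels gives $\tau\in[0,1]^{2p}$ and $x^*$, with the law of $x$, such that $x^*$ is within $\delta^{a-C}$ of $\Psi(\tau)x$ and $\HH([\tau]_a|[x]_a)\ge2pa-C$.

For a large constant $C'$, the cells $[x]_a$ and $[\tau]_{C'}$ confine $x^*$ to the $\delta^{a-C'}$-neighbourhood of one small plaque. So $\HH(\pi_a(x^*)|[x]_a)=O(1)$.

Let $\mathcal J$ be a non-zero Jacobian minor of $\Psi$ of order $\dim\fl$. It is a polynomial over $\F$. By the Remez and entropy inequalities, $\min\{a,\log_\delta|\mathcal J(\tau)|\}$ has expectation $O(1)$. Where $|\mathcal J|\ge\rho$, the preimage under $\Psi$ of a ball of radius $\delta^{a-C}$ has measure $\ll\delta^{(a-C)\dim\fl}/\rho$. Hence $\HH([x^*]_a|[x]_a)\ge a\dim\fl-O(1)$. Together with the previous paragraph, this gives $\HH([x^*]_a|\pi_a(x^*))\ge a\dim\fl-O(1)$.
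\end{proof}

\begin{lemma}\label{flow}
Let $x$ be admissible, let $k_1$ be a sufficiently small infinite integer, and let $k$ run over the integers in $[k_1,2k_1]$.
\begin{itemize}
\item[\rm(i)] Suppose $x$ is $\fw$-saturated, where $\fw\subset\g^+$ is defined over $\F$. Then $a_kx$ is saturated along the graded algebra $(\fw\cap\g_1)\oplus\pr_{\g_2}\fw$, which has the same dimension.
\item[\rm(ii)] Let $p$ be uniform on a standard compact interval of $A$ and independent of $x$. For at least $9/10$ of the $k$, the point $pa_kx$ satisfies \eqref{line} with $v=N^-$.
\item[\rm(iii)] For at least $9/10$ of the $k$, the point $x'=a_kx$ has the following property. For fresh $s$ and every standard $a$,
\begin{equation}\label{mix}
\sum_{\ell=0}^{k_1}\II\big([a_\ell x']_a;[s]_a\,\big|\,u_{-s}x'\big)\quad\text{is finite, that is, bounded by a standard number.}
\end{equation}
\end{itemize}
\end{lemma}

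\begin{proof}
(i) By overspill, \eqref{line} holds at some infinite scale $a^*$ for the vectors $v$ of a basis of $\fw$ adapted to $\fw\cap\g_1$. Conditioning on the first digits of $t$ shows that it also holds for $\ve v$ whenever $1/\ve$ is a positive integer. For $k\le a^*/3$ and standard $a$, the cell $[z]_{a^*}$ determines $[a_kz]_a$ up to $O(1)$ choices. So $a_kx$ satisfies \eqref{line} for $\ve\Ad(a_k)v$, whenever this vector is bounded. With $\ve=\delta^k$ or $\delta^{2k}$, these vectors form a basis of the graded algebra, up to $O(\delta^k)$. Now apply Lemma~\ref{generate}.

(ii) Put $\ell=\lfloor k_1^{1/3}\rfloor$, $b=\ell^2$ and $x_k=pa_kx$. With $r,s$ fresh, let $\phi_k=\Hb_b(u_r^-x_k)$ and $y=u_{-s}u^-_rx_k$. Write $a_kx=u_{s'}y'$ with $\DD(s'|y')=o(1)$. The map $(s,r,p,s')\mapsto(s,u_{-s}u_r^-pu_{s'})\in\R\times H$ is injective with Jacobian $\asymp1$. Hence $\DD(s|y)=o(1)$.

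Since $a_\ell u_sy=u^-_{\delta^{2\ell}r}x_{k+\ell}$, Lemma~\ref{step} gives
$$
\phi_k-O(1)\le\Hb_b\big(u^-_{\delta^{2\ell}r}x_{k+\ell}\big)\le\phi_{k+\ell}-\II\big([r]_{2\ell};[u_r^-x_{k+\ell}]_b\big)+o(1).
$$
As $\phi_k\ll b$, summation over $k$ shows that the last mutual information is $O(1)$ on average. At standard scales the digits of $r$ beyond $[r]_{2\ell}$ play no role. So (ii) follows from Markov's inequality.

(iii) Put $e(k,k')=\HH([a_{k'}x]_a\,|\,u_{-s}a_kx)$. Conditioning also on $[s]_{2a}$ turns $e(k,k')$ into $e(k+a,k')$. So the term of \eqref{mix} with $k+\ell=k'$ is at most $e(k,k')-e(k+a,k')$. For fixed $k'$ these differences are non-negative and sum over $k$ to $O(a^2)$. Hence the sum \eqref{mix} is $O(a^2)$ on average over $k$. By Markov's inequality it is $O(2^aa^2)$ for all integers $a\le k_1$ at once, for $9/10$ of the $k$.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}
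Every admissible point is $\R N$-saturated. Choose an admissible $x$ and a graded subalgebra $\fw\subset\g^+$ over $\F$ containing $N$, such that $x$ is $\fw$-saturated and $\dim\fw$ is as large as possible.

Let $\fl$ be generated by $\fw$ and $N^-$, and let $\fj$ be its normaliser in $\g$, with group $J$. The algebra $\fl$ contains $\h$, is perfect, and is generated by $N$ as an ideal of itself. Also $\fj=\fl+\mathfrak c$, where $\mathfrak c$ is the centraliser of $\h$ in $\fj$.

By Lemmas \ref{generate} and \ref{flow}, $pa_kx$ is $\fl$-saturated for most $k$. Multiply it by an independent $p'$, uniform on a small ball in $\exp\mathfrak c$. This element permutes the $L$-plaques and adds $a\dim(\fj/\fl)-O(1)$ to the entropy of the plaque. So $p'pa_kx$ is $\fj$-saturated. Choose $k$ so that Lemma~\ref{flow}(iii) also holds for $p'px$, and rename $p'pa_kx$ as $x$. Thus $x$ is admissible and $\fj$-saturated, and it satisfies \eqref{mix}.

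By Lemma~\ref{defect}, $\fj\ne\g$. From now on $\pi_a$ refers to $\fj$. Put $\theta(a)=\HH(\pi_a(x))$. We obtain a contradiction in each of two cases.

\medskip\noindent\textsf{Case (a)}: \emph{$\theta(a)/a\to0$ along the standard integers.}
By overspill there is an infinite $a\le k$ with $b:=\lceil\theta(a)\rceil+1=o(a)$. Put $\rho=\delta^{-b}$. By \eqref{smooth} and $a\le k$, we can write $x=u_{\delta^{-a}s}y$ with $\DD(s|y)=o(1)$. Hence for some value of $y$ there is a set $E\subset[0,\delta^{-a}]$ of proportion at least $1/\rho$ such that the points $u_sy$, $s\in E$, are possible values of $x$ and have the same $\pi_a$.

For an integer $i\ge2$ with $\rho^{2i}\le\delta^{-a}$, consider the points of $E$ with no other point of $E$ at distance in $[\rho^i,\rho^{2i}]$. They make up a proportion $\ll\rho^{-i}$ of the interval. Choose a point of $E$ outside all these sets, and let $g\Z^d$ be the corresponding lattice, with $\|g\|\le\delta^{-o(1)}$. For each standard $i\ge2$ we get
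\begin{equation}\label{return}
u_{s_i}g=\epsilon_ij_ig\gamma_i,\qquad\rho^i\le|s_i|\le\rho^{2i}.
\end{equation}
Here $\epsilon_i\in G$ is within $O(\delta^a)$ of $1$, $j_i\in J$ is bounded, and $\gamma_i$ is an integer matrix in $g^{-1}Gg$.

Pass to the residue field of the convex ring of numbers of size $\rho^{O(1)}$. It contains the field $\Bbbk'$ generated by the integers of that size, and in it $\epsilon_i=1$. Let $\mathfrak m$ be the Lie algebra of the Zariski closure of the group generated by the $\gamma_i$. It is defined over $\Bbbk'$. Its conjugate $\Ad(g)\mathfrak m\subset\g$ normalises $\fj$. By (G1), $\fj$ is not an ideal, so $\Ad(g)\mathfrak m\ne\g$.

Since $\gamma_iw_{\mathfrak m}=\pm w_{\mathfrak m}$, the polynomial $s\mapsto u_sgw_{\mathfrak m}$ is bounded at the points $s_i$, by \eqref{return}. These points are unbounded in the residue field, so the polynomial is constant there. That is, $\|Ngw_{\mathfrak m}\|\le\rho^{-i}$ for all standard $i$. By ($\Omega$2), $\Ad(g)\mathfrak m$ is an ideal, and so it lies in $\fr$. The $\gamma_i$ therefore act on the semisimple quotient through a finite group. This contradicts \eqref{return}, because $u_s$ has norm $\asymp s^2$ on $\g/\fr$.

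\medskip\noindent\textsf{Case (b)}: \emph{$\theta(a)/a\not\to0$.}
We shall enlarge $\fw$. Write $x=u_sy$ with $s$ fresh. Then $y$ is $\fj$-saturated, with constant $C_0$ say, and $\HH(\pi_a(y))=\theta(a)+o(1)$. There is a standard integer $C_1$ such that
\begin{equation}\label{window}
\theta(M+C_1)-\theta(M)\ge C_0+2
\end{equation}
for arbitrarily large standard $M$. Fix a standard $a$, and then such an $M$ which is very large in terms of $a$. The constants below depend on neither $a$ nor $M$. Put $e=\dim\fj$, and let $\pr$ be the orthogonal projection of $\g$ onto $\fj^\perp$.

\smallskip\noindent\emph{A pair of points.}
Fix a point $y_*$ in each cell of $\pi_M$. Write $y=\exp(v_y)\,j\,y_*$ with $v_y\in\fj^\perp$ and $j\in J$ small. Let the plaque of $y$ pass through $\exp(\xi_y)y_*$, where $\xi_y\in\fj^\perp$. Both $v_y$ and $\xi_y$ are $O(\delta^M)$.

Put $\mathcal Q=(\pi_M(y),[j]_{3M})$. Let $z$ be a conditionally independent copy of $y$ given $(\mathcal Q,s)$, and put $\Theta=(\pi_{3M}(y),\pi_{3M}(z))$. Then
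\begin{equation}\label{indep}
\II(s;y,z)\le2\II(s;y)=o(1).
\end{equation}
We have $\HH(\mathcal Q|\pi_M(y))\le3Me+o(1)$, while saturation gives $\HH(\mathcal Q|\pi_{3M}(y))\ge3Me-C_0-o(1)$. Hence
$$
\II\big(\pi_{3M}(y);\mathcal Q,s\,\big|\,\pi_M(y)\big)\le C_0+o(1).
$$
This has two consequences. The first, by conditional independence, is
\begin{equation}\label{still}
\HH\big([z]_{3M}\,\big|\,\Theta,s\big)\ge3Me-2C_0-o(1).
\end{equation}
The second, by \eqref{window}, is $\HH(\pi_{M+C_1}(z)\,|\,y,s)\ge1$. Given $y$, this variable has $O(\delta^{-DC_1})$ values. So there is an event $\mathcal E$, determined by $\Theta$ and of probability $\gg1$, on which $\|\xi_z-\xi_y\|\gg\delta^{M+C_1}$.

\smallskip\noindent\emph{The displacement.}
The vector $v_y$ is defined by $\exp(v_y)\in J\exp(\Ad(j)\xi_y)$, and similarly for $z$. Expanding to second order, we get
$$
z=\exp\big(w(j)+O(\delta^{3M})\big)y,\qquad w(j)=\pr\Ad(j)(\xi_z-\xi_y)+O(\delta^{2M}).
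$$
Here $w$ is a quadratic polynomial in $\Ad j$ which is determined by $\Theta$, and $w(hj)=\Ad(h)w(j)$ for $h\in H$. Write $w=w_0+w_1+w_2$, where $w_i$ lies in the isotypic $H$-component of highest weight $i$. All suprema below are over the unit ball of $J$.

The module $\g/\fj$ has no $\fl$-invariant vectors. Indeed, $[\fl,\xi]\subset\fj$ implies $[\fl,\xi]=[[\fl,\fl],\xi]\subset\fl$. Since $N$ generates $\fl$ as an ideal, $N$ acts non-trivially on every non-zero $\fl$-submodule of $\g/\fj$. Everything here is defined over $\F$, so
$$
\sup_j\big\|[N,\pr\Ad(j)\xi]\big\|\ge\delta^C\|\xi\|\qquad(\xi\in\fj^\perp).
$$

On $\mathcal E$, let $\ell$ be the least integer for which $W=\delta^{-\ell}w_1+\delta^{-2\ell}w_2$ satisfies $\sup\|\pr W\|\ge1$. Then
$$
M/3\le\ell\le M+C,\qquad\sup\|W\|\le\delta^{-C},\qquad\sup\big\|[N,\pr W]\big\|\gg1,
$$
the last by $H$-equivariance. Along one-parameter subgroups, $W$ solves a linear differential equation of bounded order with bounded coefficients. So $\|[N,\pr W(j)]\|<\delta^{C_2}$ only on a set of $j$ of measure $\ll\delta^{\alpha C_2}$. By \eqref{still} this has probability $O(1/C_2)$. Take $C_2$ large and remove this event from $\mathcal E$. Since $W$ is $\delta^{-C}$-Lipschitz, we may do so in terms of $\Theta$ and $[j]_{M/4}$.

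Evaluate $W$ at a fixed point of the cell $[j]_{M/4}$. Let $q(s)=q_1(s)+q_2(s)$ be the $\g^+$-component of $\Ad(u_s)W$, and put $\varphi(s)=\exp q(s)$. The $\fj$-component of $q_1$ is $O(\delta^{M-C})$, and we discard it. Then
\begin{equation}\label{poly}
\begin{gathered}
\deg q\le2,\qquad\|q\|\le\delta^{-C},\qquad q_1(s)\in\fj^\perp,\\
\text{some non-constant coefficient of $\pr q$ has size at least }\delta^{C}.
\end{gathered}
\end{equation}
The points $y'=a_\ell u_sy$ and $z'=a_\ell u_sz$ satisfy
\begin{equation}\label{drift}
\operatorname{dist}\big(z',\varphi(s)y'\big)\le\delta^{M/5}.
\end{equation}
Put $\Theta'=(\Theta,[j]_{M/4})$. This is a function of $(y,z)$, and it determines $\mathcal E$, $\ell$ and $q$.

\smallskip\noindent\emph{The old symmetries survive.}
Let $v\in\fw\cap\g_i$ be bounded and let $t$ be fresh. Then
$$
\exp(tv)z'=a_\ell u_sz_t,\qquad z_t=\exp\big(\delta^{i\ell}t\Ad(u_{-s})v\big)z.
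$$
Given $\Theta'$, the point $z_t$ stays $O(\delta^{3M})$-close to a piece of a $J$-orbit of size $O(\delta^{M/4})$. So $[z_t]_{3M}$ has conditional entropy at most $(3M-M/4)e+o(1)$. By \eqref{still}, given also $s$ and $t$, its entropy is at least $(3M-M/4)e-C$. Since $3M\ge2\ell+a$, it follows that $\II(t;[\exp(tv)z']_a\,|\,\Theta')\le C$ on $\mathcal E$.

\smallskip\noindent\emph{A new symmetry.}
The pairs $(y,s)$ and $(z,s)$ have the same law. For large $M$, the terms of \eqref{mix} with $M/3\le\ell\le2M$ add up to less than $1/2$. Together with \eqref{indep} this gives, on $\mathcal E$,
$$
\II\big([y']_a;[s]_a\,\big|\,y,z\big)\le C,\qquad\II\big([z']_a;[s]_a\,\big|\,y,z\big)\le C.
$$
Let $s^*$ be a conditionally independent copy of $s$ given $(y,z,[y']_a)$, and put $z^*=a_\ell u_{s^*}z$. Given $\Theta'$, the point $z^*$ has the law of $z'$. By \eqref{drift} it is within $\delta^{a-C}$ of $\varphi(s^*)\varphi(s)^{-1}z'$. Moreover
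$$
\HH\big([s,s^*]_a\,\big|\,[z']_a,\Theta'\big)\ge\HH\big([s]_a\,\big|\,[z']_a,y,z\big)+\HH\big([s]_a\,\big|\,[y']_a,y,z\big)\ge2a-C.
$$

\smallskip\noindent\emph{Conclusion.}
By Markov's inequality we can fix a value of $\Theta'$ in $\mathcal E$ for which these bounds hold with a larger $C$, and for which $\DD(s|z)=o(1)$. Let $x'$ be $z'$ conditioned on this value. By \eqref{smooth} it is admissible. At scale $a$, and hence at all coarser scales, it satisfies \eqref{line} for a basis of $\fw$, and it satisfies \eqref{symm} for $\Phi(s,s^*)=\varphi(s^*)\varphi(s)^{-1}$.

The constants do not depend on $a$. By overspill there is an admissible $x'$, together with a polynomial $q$ as in \eqref{poly}, for which this holds at all standard scales. We may replace $q$ by its representative over $\F$.

The image of $\Phi$ is not contained in $\exp\fw$. If $q_1$ is non-constant, this is seen in the $\g_1$-component. Otherwise $\Phi=\exp(q_2(s^*)-q_2(s))$, and $\pr q_2$ is non-constant. By Lemma~\ref{generate}, $x'$ is saturated along a subalgebra of $\g^+$ strictly larger than $\fw$. Lemma~\ref{flow}(i) now contradicts the maximality of $\fw$. \qed

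\section{Proofs of Theorems \ref{t2} and \ref{t3}}\label{end}

Let $\vt$ be as in \S\ref{groups}. Let $f:P\Z^d\to[0,1]$ have a tame Lipschitz constant, and let $1/\sigma$ be tame. We claim that for every interval $I'\subset I$
\begin{equation}\label{sandwich}
|I'|\inf_x\int_{Z_x}f-O(\sigma)\ \le\ \int_{I'}f\big(g(x)\Z^d\big)\,dx\ \le\ |I'|\sup_x\int_{Z_x}f+O(\sigma).
\end{equation}
Take $I_0$ from Proposition~\ref{hull} with $R_0=1/\sigma$, and let $x\in I_0$. By Taylor's formula, for small $c>0$ and $0\le s\le e^{cT}$ the lattice $g(x+se^{-t_*})\Z^d$ is negligibly close to $b\exp(sN_x)\Z^d$. By Theorem~\ref{t4} there is $h\in[e^{-t_*},e^{-t_*/2}]$ such that the mean of $f(g(\cdot)\Z^d)$ over $[x,x+h]$ is within $\sigma$ of $\int_{Z_x}f$. Going from left to right, cover $I_0\cap I'$ by non-overlapping intervals of this kind. This proves \eqref{sandwich}.

\medskip\noindent\emph{Proof of Theorem \ref{t3}.}
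If the theorem is false, an ultralimit of counterexamples has $T=|\vt|$ infinite, $\|f\|_{\rm Lip}=1$, and an error which is not negligible. But $Z_x=X$ by Proposition~\ref{hull}. This contradicts \eqref{sandwich}. \qed

\medskip\noindent\emph{Proof of Theorem \ref{t2}.}
Put $T=\log(Q_1\cdots Q_n)$ and $\upsilon=\eta_1\cdots\eta_mQ_1\cdots Q_n$. If the theorem is false, an ultralimit of counterexamples gives a set of measure greater than $\Upsilon(\upsilon+e^{-T/\Upsilon})$, with $\Upsilon$ infinite. Then $T$ is infinite and $\upsilon<1$. After increasing the $\eta_i$ if necessary, we may assume that $\upsilon\ge e^{-T/\Upsilon}$ and that the measure exceeds $\Upsilon\upsilon$. In particular $1/\upsilon$ is tame.

Choose $\vt$ as in \S\ref{groups} with $t_i=-\log\eta_i+o(T)$ and $t_{m+j}=\log Q_j+o(T)$. Consider the box
$$
E=g_\vt\Big(\prod_i[-\eta_i,\eta_i]\times\prod_j[-Q_j,Q_j]\Big).
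$$
Its sides are $e^{o(T)}$. Since $Q_j\ge1$, we have $\operatorname{vol}'(2E)\ll\upsilon$. Let $\chi$ be a bump function equal to $1$ on $E$ and supported in $2E$, and put $f(\Lambda)=\max\{\chi(v):v\in\Lambda\smallsetminus V_0\}$. This function has a tame Lipschitz constant on $P\Z^d$, and $f(g(x)\Z^d)=1$ whenever the system is soluble at $x$. By \eqref{sandwich} with $\sigma=\upsilon$ and Lemma~\ref{siegel}, the set of such $x$ has measure $O(\upsilon)$. This is a contradiction. \qed

\section{Final remarks}

\subsection{Weighted approximation}
Theorem~\ref{t2} and the Borel--Cantelli lemma also give the convergence half of the non-multiplicative conjecture of \cite[\S7.4]{BKM}, with arbitrary weights. We have not treated the divergence half of that conjecture. The argument of \S\ref{deduce} relies on the freedom to choose generic weights.

\subsection{Intermediate groups}
Proper subgroups do occur in Proposition~\ref{hull}. The symmetric $2\times2$ matrices are weakly non-planar by \cite[Proposition~3.2]{BKM}, and for $t_1=t_3$, $t_2=t_4$ their translates stay on a closed orbit of $\operatorname{Sp}_4$. So Theorem~\ref{t3} cannot hold for all weights, although Theorem~\ref{t2} does. Our proofs give no numerical value for the exponent $c$ in either theorem.

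\subsection{Other settings}
Analyticity is used to reduce to curves and to keep all auxiliary functions uniformly good. It would be natural to replace it by finite smoothness. It would also be of interest to obtain an inhomogeneous version of Theorem~\ref{t1}, in line with \cite[\S6]{BKM}.

\end{document}
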